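\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\df}{\mathrm{def}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Deformations of quantized symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

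\begin{abstract}
We prove the conjecture of Dolgushev and Etingof that the deformations of a quantized symplectic orbifold $X/G$ are unobstructed. There is a universal deformation, and its parameter space is the second orbifold cohomology of $X/G$.

The proof deforms the algebra together with a non-degenerate cyclic cycle. As happens for symplectic groupoids, the deformation complex of such a pair is a mapping cone, which has a de Rham model and leads to a Moser theorem.

We also show that the universal deformation can be chosen without poles in $\hbar$. This classifies all quantizations of the crossed product $\Oo(X)\rtimes G$ by formal series in the second orbifold cohomology.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the deformations of the algebra obtained by quantizing a symplectic orbifold $X/G$. We show that they are unobstructed, construct the universal one, and use it to classify the quantizations of $X/G$.

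Let a finite group $G$ act faithfully on a connected symplectic space $(X,\omega)$, which is either a smooth complex affine variety or a closed manifold. Let $\Oo$ be its algebra of functions. An invariant star product turns $\Oo((\hbar))$ into an algebra $W$ over the field $K=\C((\hbar))$. The quotient is then described by the algebra of invariants $W^G$, or by the crossed product $W\rtimes G$, which is the quantized convolution algebra of the action groupoid.

When $G$ is trivial, $W$ is deformed by varying the characteristic class of the star product in $H^2(X)$ \cite{Fedosov,Deligne,NT,BK}. Fixed points give rise to further deformations. Dolgushev and Etingof \cite{DE} proved, for affine $X$, that the Hochschild cohomology of both $W^G$ and $W\rtimes G$ is $H^\bullet_\orb\otimes K$, where
\begin{equation}\label{eq-orb}
H^p_\orb=\Big(\bigoplus_{g\in G}\ \bigoplus_{Y\in\pi_0(X^g)}H^{p-\codim Y}(Y,\C)\Big)^G
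\end{equation}
is the Chen--Ruan cohomology of $X/G$. The smooth counterpart was obtained in \cite{NPPT}. Thus there is one new infinitesimal deformation for each $G$-orbit of pairs $(g,Y)$ with $Y$ of codimension two. The obstruction space $H^3_\orb$ is in general non-zero. Dolgushev and Etingof conjectured in \cite{DE} that the deformations are nevertheless unobstructed, so that there is a universal deformation parametrized by $H^2_\orb$.

The conjecture has been confirmed in several special cases. For linear actions, the universal deformation is the symplectic reflection algebra of Etingof and Ginzburg \cite{EG}. For cotangent bundles, with an action lifted from the base, it is the global Cherednik algebra of Etingof \cite{Etingof}; see also \cite{Vitanov}. Symmetric powers of affine surfaces with $b_1=0$ were studied in \cite{EO}. Halbout and Tang \cite{HT} used Dunkl operators to construct the new deformations for smooth orbifolds with isotropy $\mathbb{Z}_2$. In a related direction, filtered quantizations of conical symplectic singularities were classified by Losev \cite{Losev}. To our knowledge the general case has remained open, and it is our first result (see Theorems \ref{thm-universal} and \ref{thm-invariants}).

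\begin{theorem}\label{intro-1}
Let $r=\dim H^2_\orb$. The algebra $W\rtimes G$ has a universal deformation over $K[[t_1,\dots,t_r]]$. If $X$ is affine, so does $W^G$. In particular, the deformations of these algebras are unobstructed.
\end{theorem}

The conjecture concerns algebras in which $\hbar$ has been inverted, and it allows poles of any order in $\hbar$. We prove that no poles are needed. This extends to orbifolds the classification of star products on a symplectic manifold (see Theorems \ref{thm-universal} and \ref{thm-classification}).

\begin{theorem}\label{intro-2}
The universal deformation of $W\rtimes G$ can be chosen to be defined over $\C[[\hbar,t_1,\dots,t_r]]$, and constant modulo $\hbar$. Substituting power series in $\hbar$ for the parameters gives a bijection
\[
\hbar H^2_\orb[[\hbar]]\ \longrightarrow\ \{\text{quantizations of }\Oo\rtimes G\}\big/\text{equivalence}.
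\]
\end{theorem}

Here a quantization of $\Oo\rtimes G$ is any formal deformation whose first order term is cohomologous to the one given by the Poisson bracket. It need not come from an invariant star product.

Our presentation of the deformation complex and our Moser theorem are modelled on the approach of C\'ardenas, Mestre and Struchiner to deformations of symplectic groupoids \cite{CMS}. They deform a groupoid and its symplectic form together, so that the deformation complex is a mapping cone. Non-degeneracy of the form identifies this cone with a part of the Bott--Shulman--Stasheff double complex, and a Moser argument shows that a deformation with exact class is trivial. We replace the groupoid by its quantized convolution algebra $\A=W\rtimes G$, the symplectic form by a non-degenerate cyclic cycle $\eta$, and the Bott--Shulman--Stasheff complex by the $(b,B)$-complex of Connes. The outcome is the following (see Theorems \ref{thm-model} and \ref{thm-moser}).

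\begin{theorem}\label{intro-3}
The deformation complex of the pair $(\A,\eta)$ is quasi-isomorphic to the negative cyclic complex of $\A$, up to a shift.

A one-parameter deformation of $\A$ is trivial if and only if the line spanned by the deformed class $[\eta_t]$ in periodic cyclic homology is parallel for the Gauss--Manin connection.
\end{theorem}

The homology of this de Rham model embeds into periodic cyclic homology, which does not change under deformations. This is what makes the obstructions vanish.

Several ingredients come from elsewhere. De Thanhoffer de V\"olcsey and Van den Bergh \cite{TV} showed that deformations of Calabi--Yau algebras are controlled by negative cyclic homology, and that their obstructions vanish in periodic cyclic homology. That degeneration of the Hodge to de Rham spectral sequence should imply unobstructedness is the noncommutative Bogomolov--Tian--Todorov principle of \cite{KKP}. Our proof of Theorem \ref{thm-unobstructed} is a form of the $T^1$-lifting argument of Ran and Kawamata \cite{Ran,Kawamata}. We give direct proofs, since our complexes are completed in $\hbar$. The step specific to the present problem is Proposition \ref{prop-key}, where one dimension count gives both the degeneration and a bound on the $\hbar$-torsion. The bound on the torsion is the reason for Theorem \ref{intro-2}.

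We treat only global quotients by finite groups. All parameters are formal and enter the product multiplied by $\hbar$, so we do not construct the analogue of the symplectic reflection algebras with $\hbar=0$.

\subsection*{Outline of the paper}

Section 2 recalls the Cartan calculus on Hochschild complexes and describes it for $\Oo\rtimes G$. Section 3 defines quantizations and their deformations, and Section 4 computes their homology. In Section 5 we introduce the deformation complex and its de Rham model. Section 6 contains the Moser theorem and the vanishing of the obstructions. In Section 7 we prove Theorems \ref{intro-1} and \ref{intro-2}, and Section 8 gives examples.

\subsection*{Notation and conventions}

We work in one of two settings.
\begin{enumerate}
\item[(A)] $X$ is a connected smooth affine variety over $\C$, $\omega$ is algebraic, and $\Oo$ is the algebra of regular functions. Dimensions are complex.
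\item[(S)] $X$ is a closed connected manifold and $\Oo=C^\infty(X,\C)$. Dimensions are real, tensor products over $\C$ are completed projective tensor products, and multilinear maps are continuous.
\end{enumerate}
In both cases $\dim X=2n>0$.

A \emph{base} is either a local Artin algebra or a formal power series algebra, with residue field the ground field. Its maximal ideal is denoted by $\mm$. For a power series algebra $R$, the symbol $V\otimes R$ means power series with coefficients in $V$. We write $R_k=K[t_1,\dots,t_r]/\mm^k$, and $S^k$ for the homogeneous polynomials of degree $k$. Commutators are graded.

We repeatedly use the following fact: an $R$-linear chain map between complexes of the form $V\otimes R$ is a quasi-isomorphism if it is one modulo $\mm$.

\section{Background}

General references for this section are \cite{Loday,Getzler,TT}.

\subsection{Hochschild cochains and deformations}

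Let $(\A,m)$ be a unital algebra in characteristic zero, and let $\bar\A$ be its quotient by the scalars. The normalized cochains $C^p(\A)=\Hom(\bar\A^{\otimes p},\A)$ carry the Gerstenhaber bracket and the differential $\delta=[m,\cdot]$. Their cohomology is $HH^\bullet(\A)$. Using all cochains instead gives the same cohomology and the same deformation theory.

A \textbf{deformation} of $\A$ over a base $R$ is a product $m_t=m+D$, with $D\in C^2(\A)\otimes\mm$ and $\delta D+\frac12[D,D]=0$. We write $\delta_t=[m_t,\cdot]$. Two deformations are \textbf{equivalent} if they are related by a map $e^V$ with $V\in C^1(\A)\otimes\mm$. The action of $e^V$ is given by
\begin{equation}\label{eq-gauge}
e^V\cdot m_t-m_t=-\Theta_V(\delta_tV),\qquad \Theta_V=\sum_{j\geq0}\frac{(\ad V)^j}{(j+1)!}.
\end{equation}

A deformation over a power series algebra is \textbf{universal} if every deformation over an Artin base is equivalent to its pullback along a unique local homomorphism. In that case every deformation lifts along every surjection of Artin bases, that is, deformations are \textbf{unobstructed}.

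\subsection{Cyclic homology and the Cartan formula}

The normalized chains $C_k(\A)=\A\otimes\bar\A^{\otimes k}$ carry the Hochschild differential $b$ and the Connes differential $B$. With $u$ a variable of degree $-2$, the negative and periodic cyclic complexes are
\[
CC^-_k=\prod_{j\geq0}u^jC_{k+2j},\qquad CC^\per_k=\prod_{j\in\mathbb{Z}}u^jC_{k+2j},\qquad \dd=b+uB.
\]
The homologies of $C_\bullet$, $CC^-_\bullet$ and $CC^\per_\bullet$ are denoted by $HH_\bullet$, $HC^-_\bullet$ and $HP_\bullet$.

A cochain $F\in C^p(\A)$ defines three operators on chains. They are the Lie derivative $L_F$, of degree $1-p$, the cap product
\[
\iota_F(a_0\otimes\dots\otimes a_k)=\pm\, a_0F(a_1,\dots,a_p)\otimes a_{p+1}\otimes\dots\otimes a_k,
\]
and an operator $S_F$ of degree $2-p$. Put $I_F=\iota_F+uS_F$. The operator $L_F$ does not involve the product, and replacing $m$ by $m+D$ replaces $b$ by $b+L_D$.

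\begin{theorem}[\cite{Getzler}, see also \cite{TT}]
With a suitable choice of signs,
\begin{equation}\label{eq-cartan}
[\dd,L_F]=L_{\delta F},\qquad [\dd,I_F]+I_{\delta F}=uL_F.
\end{equation}
\end{theorem}

These are identities between explicit finite sums. They therefore hold over any base, and on all the completed complexes used below.

\subsection{The crossed product}

Let $\A_0=\Oo\rtimes G$, with product $m_0$. The Poisson bracket defines the Hochschild cocycle
\[
P(fg,f'g')=\tfrac12\{f,g(f')\}\,gg',\qquad f,f'\in\Oo,\quad g,g'\in G.
\]
Let $IX=\coprod_gX^g$. Each component of $IX$ is symplectic, and its cohomology is finite dimensional. We denote by $N$ the total dimension of $H^\bullet(IX,\C)^G$, which is also the total dimension of $H^\bullet_\orb$.

We use the equivariant Hochschild--Kostant--Rosenberg theorem; see \cite{GJ,Baranovsky} for (A) and \cite{BN} for (S). It gives a quasi-isomorphism of mixed complexes
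\begin{equation}\label{eq-hkr}
(C_\bullet(\A_0),b,B)\longrightarrow(\Omega^\bullet(IX)^G,0,d_{dR}).
\end{equation}
If $a_0,\dots,a_k\in\Oo$ are fixed by $g$, this map sends the cycle
\begin{equation}\label{eq-cycles}
\sum_\sigma\mathrm{sgn}(\sigma)\,a_0g\otimes a_{\sigma(1)}\otimes\dots\otimes a_{\sigma(k)}
\end{equation}
to the $G$-average of the form $a_0\,da_1\wedge\dots\wedge da_k$ on $X^g$. Let $\eta_0\in HH_{2n}(\A_0)$ be the class of the form $\omega^n$ on the component $X$ of $IX$ indexed by $g=1$.

\begin{proposition}\label{prop-classical}
The algebra $\A_0$ has the following properties.
\begin{enumerate}
\item $HH_k(\A_0)=0$ for $k>2n$, and $\dim HP_0(\A_0)+\dim HP_1(\A_0)=N$.
\item Cap product with $\eta_0$ is an isomorphism $HH^p(\A_0)\to HH_{2n-p}(\A_0)$.
\item The operator $L_P$ induces a differential on $HH_\bullet(\A_0)$ whose homology in degree $2n-p$ is $H^p_\orb$. In degree $2n$ this homology is spanned by $\eta_0$.
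\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from \eqref{eq-hkr}.

Since $G$ is finite, restriction and inclusion give isomorphisms
\[
HH^\bullet(\A_0)=H^\bullet(\Oo,\A_0)^G,\qquad HH_\bullet(\A_0)=H_\bullet(\Oo,\A_0)_G,
\]
which are compatible with cap products. So (2) follows from the fact that cap product with the invariant volume form $\omega^n$ is an isomorphism $H^p(\Oo,\A_0)\to H_{2n-p}(\Oo,\A_0)$. In case (A) this is Van den Bergh duality \cite{VdB,Lambre}. In case (S) both sides localize over $X/G$, and in linear charts they are computed by the Koszul complex of the diagonal \cite[Section 3]{NPPT}. There the cap product is contraction with the volume form, which is an isomorphism of complexes.

For (3), every function on $X^g$ extends to a $g$-invariant function on $X$. Hence the cycles \eqref{eq-cycles} span $HH_\bullet(\A_0)$. For $g$-invariant functions, the Poisson bracket of $X$ restricts to that of $X^g$. The computation of \cite{Brylinski} then shows that $L_P$ acts on these cycles as the Koszul differential of the symplectic space $X^g$, up to sign. On a component $Y$, the symplectic star operator identifies the homology of this differential in degree $k$ with $H^{\dim Y-k}(Y,\C)$ \cite{Brylinski}. For $k=2n-p$ we obtain \eqref{eq-orb}. The action is faithful and $X$ is connected, so only $g=1$ contributes to $p=0$. Finally, the star operator takes $\omega^n$ to a non-zero constant.
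\end{proof}

\section{Quantizations and their deformations}

\begin{definition}
A \textbf{quantization} of $\A_0$ is a deformation $m=m_0+\hbar m_1+\cdots$ over $\C[[\hbar]]$ such that $m_1$ is cohomologous to $P$. We write $\A_+=(\A_0[[\hbar]],m)$ and $\A=\A_+[\hbar^{-1}]$.
\end{definition}

\begin{example}
Let $\star$ be a $G$-invariant star product on $X$, with unit $1$ and with commutator $\hbar\{\cdot,\cdot\}+O(\hbar^2)$. Such products exist by Fedosov's construction, applied to an invariant connection \cite{Fedosov,BK}. The crossed product of $\star$ with $G$ is a quantization of $\A_0$, and for it $\A=W\rtimes G$. Since $G$ is finite, every $G$-equivariant quantization of $X$ can be written in this way.
\end{example}

If $C$ is any one of the complexes $C^\bullet$, $C_\bullet$, $CC^-$, $CC^\per$, we put
\[
C(\A_+)=C(\A_0)[[\hbar]],\qquad C(\A)=C(\A_+)[\hbar^{-1}],
\]
with the differentials determined by $m$. Thus $C^\bullet(\A)$ is the complex of $\hbar$-adically continuous cochains, which is the one relevant to \cite{DE}. Deformations of $\A$ are defined using this complex, over bases with ground field $K$. For a deformation $m_t$ over $R$, we write $C(m_t)$ for $C(\A)\otimes R$ with the deformed differential.

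The following notion takes the place of a multiplicative symplectic form.

\begin{definition}
A \textbf{fundamental cycle} of $\A$ is a cycle $\eta=\eta^0+u\eta^1+\cdots$ in $CC^-_{2n}(\A)$ for which the chain map
\[
\eta^\flat:C^p(\A)\longrightarrow C_{2n-p}(\A),\qquad F\longmapsto(-1)^p\iota_F\eta^0,
\]
is a quasi-isomorphism.

A \textbf{deformation of the pair} $(\A,\eta)$ consists of a deformation $m_t$ of $\A$ and a cycle $\eta_t\in CC^-_{2n}(m_t)$ that reduces to $\eta$ modulo $\mm$.
\end{definition}

Non-degeneracy is preserved by deformations: $\eta_t^\flat$ is a quasi-isomorphism, because it is one modulo $\mm$.

\section{The homology of a quantization}

We begin with two lemmas. The first is the invariance of periodic cyclic homology under deformations \cite{Goodwillie,Getzler}. We apply it both to $\A_+$, viewed as a deformation of $\A_0$, and to deformations of $\A$.

\begin{lemma}\label{lem-rigid}
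Let $m_t$ be a deformation of an algebra with product $m$, over a base $R$ that is a power series algebra or its quotient by a power of $\mm$. There is an $R$-linear isomorphism of complexes $CC^\per(m)\otimes R\to CC^\per(m_t)$ that is the identity modulo $\mm$.
\end{lemma}

\begin{proof}
Let $\mathcal{E}=\sum t_i\partial_i$ be the Euler derivation of $R$. Applying it to $[m_t,m_t]=0$ gives $\delta_t(\mathcal{E}m_t)=0$. Since $[\mathcal{E},\dd_t]=L_{\mathcal{E}m_t}$, formula \eqref{eq-cartan} shows that
\[
\mathcal{N}=\mathcal{E}+u^{-1}I_{\mathcal{E}m_t}
\]
commutes with $\dd_t$. The second term of $\mathcal{N}$ raises the degree in $t$, and the first is invertible in each positive degree. Hence each $v\in CC^\per(m)$ has a unique lift $\tilde v$ with $\mathcal{N}\tilde v=0$. By uniqueness, $v\mapsto\tilde v$ is a chain map. Its $R$-linear extension is the required isomorphism.
\end{proof}

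\begin{lemma}\label{lem-bockstein}
Let $(C,b_0)$ be a complex of vector spaces over $\C$, and let $b=b_0+\hbar b_1+\cdots$ be a differential on $C[[\hbar]]$, with homology $M$. Let $\beta$ be the differential induced by $b_1$ on $H=H(C,b_0)$. Assume that $E=H(H,\beta)$ has finite total dimension. Then $\dim_KM[\hbar^{-1}]\leq\dim E$. If equality holds, then:
\begin{enumerate}
\item every class in $\ker\beta$ is the reduction modulo $\hbar$ of a class in $M$;
\item the torsion of $M$ is killed by $\hbar$, and its reduction modulo $\hbar$ lies in $\im\beta$;
\item classes in $M$ whose reductions represent a basis of $E$ form a basis of $M[\hbar^{-1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the homological perturbation lemma, $(C[[\hbar]],b)$ is homotopy equivalent to $(H[[\hbar]],\hbar\gamma)$, where $\gamma=\beta+O(\hbar)$. By the same lemma, $(H[[\hbar]],\gamma)$ is homotopy equivalent to $(E[[\hbar]],\gamma')$, where $\gamma'=O(\hbar)$. Both equivalences are $\C[[\hbar]]$-linear, and they induce the identity on homology modulo $\hbar$. This gives the inequality, with equality exactly when $\gamma'=0$.

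Suppose that $\gamma'=0$. Then $\ker\gamma/\im\gamma\cong E[[\hbar]]$ is free, while $M=\ker\gamma/\hbar\im\gamma$. So the torsion of $M$ is $\im\gamma/\hbar\im\gamma$, which proves (2), and the quotient of $M$ by its torsion is $E[[\hbar]]$, which proves (3). For (1), every class in $E$ lifts to a $\gamma$-cycle, and a boundary $\beta w$ lifts to $\gamma w$.
\end{proof}

For the cochains of a quantization, the operator $\beta$ is the map induced by $[P,\cdot]$ on $HH^\bullet(\A_0)$. We denote its cohomology by $E^\bullet$. It does not depend on the quantization.

\begin{proposition}\label{prop-key}
Let $\A_+$ be any quantization of $\A_0$.
\begin{enumerate}
\item For all $k$, the map $HC^-_k(\A)\to HP_k(\A)$ is injective and the map $HC^-_k(\A)\to HH_k(\A)$ is surjective.
\item $\A$ has a fundamental cycle $\eta$, and $HC^-_{2n}(\A)=K[\eta]$.
\item $E^\bullet\cong H^\bullet_\orb$, and the three conclusions of Lemma \ref{lem-bockstein} hold for the complex $C^\bullet(\A_+)$. In particular $HH^\bullet(\A)\cong H^\bullet_\orb\otimes K$.
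\end{enumerate}
\end{proposition}

The last isomorphism is the theorem of \cite{DE} and \cite{NPPT}. The argument below recovers it.

\begin{proof}
By Proposition \ref{prop-classical}(1) and $\hbar$-adic completeness, $HH_k(\A_+)=0$ for $k>2n$. By $u$-adic completeness, $HC^-_k(\A_+)=0$ for $k>2n$. The same then holds for $\A$.

Lemma \ref{lem-bockstein} applies to $C_\bullet(\A_+)$, with $\beta$ induced by $L_P$. Together with Proposition \ref{prop-classical}(3), it gives $\sum_k\dim_KHH_k(\A)\leq N$. On the other hand, Lemma \ref{lem-rigid} gives $HP_\bullet(\A)\cong HP_\bullet(\A_0)\otimes K$.

Now consider the exact sequence
\[
\cdots\to HC^-_{k+2}(\A)\xrightarrow{\,u\,}HC^-_k(\A)\to HH_k(\A)\to HC^-_{k+1}(\A)\to\cdots.
\]
It shows that
\begin{equation}\label{eq-ineq}
\dim_KHC^-_k(\A)\leq\dim_KHC^-_{k+2}(\A)+\dim_KHH_k(\A).
\end{equation}
The negative and periodic complexes coincide in degrees at most $1$, so $HC^-_k=HP_k$ for $k\leq0$. Summing \eqref{eq-ineq} over $k\geq-1$, we obtain
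\[
N=\dim_KHP_0(\A)+\dim_KHP_{-1}(\A)\leq\sum_k\dim_KHH_k(\A)\leq N.
\]
Therefore all of these inequalities are equalities.

Equality in \eqref{eq-ineq} means that $u$ is injective and that $HC^-_k\to HH_k$ is surjective. The map $HC^-_k\to HP_k$ is identified with a high power of $u$, so it is injective. This proves (1).

Equality also holds in Lemma \ref{lem-bockstein} for $C_\bullet(\A_+)$. Hence $\eta_0$ lifts to a Hochschild cycle $\eta^0$ of $\A_+$, whose class spans $HH_{2n}(\A)$. Since $HC^-_k(\A_+)=0$ for $k>2n$, this cycle extends to a cycle $\eta\in CC^-_{2n}(\A_+)$, and $HC^-_{2n}(\A)=HH_{2n}(\A)$. The map
\[
\eta^\flat:C^\bullet(\A_+)\to C_{2n-\bullet}(\A_+)
\]
is a quasi-isomorphism modulo $\hbar$, by Proposition \ref{prop-classical}(2), and so it is a quasi-isomorphism. This proves (2).

Being a $\C[[\hbar]]$-linear chain map, $\eta^\flat$ intertwines the operators $\beta$ of the two complexes. Thus $E^\bullet\cong H^\bullet_\orb$, and equality holds in Lemma \ref{lem-bockstein} for $C^\bullet(\A_+)$ as well. This proves (3).
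\end{proof}

From now on we fix a quantization $\A_+$ and a fundamental cycle $\eta$ of $\A$.

\section{The deformation complex of the pair}

A first order deformation $(m+tF,\eta+t\zeta)$ of the pair is subject to the equations $\delta F=0$ and $L_F\eta+\dd\zeta=0$. This suggests the following definition.

\begin{definition}
The \textbf{deformation complex} of $(\A,\eta)$ is the mapping cone
\[
C^p_\df(\A,\eta)=C^p(\A)\oplus CC^-_{2n+2-p}(\A),\qquad \DD(F,\zeta)=\big(\delta F,\ (-1)^pL_F\eta+\dd\zeta\big).
\]
For a deformation $(m_t,\eta_t)$, the same formula defines a complex $C^\bullet_\df(m_t,\eta_t)$, with differential $\DD_t$.
\end{definition}

The first identity in \eqref{eq-cartan} gives $\DD^2=0$.

\begin{theorem}\label{thm-model}
For every deformation $(m_t,\eta_t)$ of the pair, the map
\[
\Phi:C^p_\df(m_t,\eta_t)\longrightarrow CC^-_{2n-p}(m_t),\qquad\Phi(F,\zeta)=(-1)^pI_F\eta_t+u\zeta,
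\]
is a quasi-isomorphism. We call its target the \textbf{de Rham model} of the deformation complex.
\end{theorem}

\begin{proof}
By \eqref{eq-cartan} and $\dd_t\eta_t=0$,
\[
\dd_t\Phi(F,\zeta)=(-1)^p\big(uL_F\eta_t-I_{\delta_tF}\eta_t\big)+u\,\dd_t\zeta=\Phi\big(\DD_t(F,\zeta)\big).
\]
So $\Phi$ is a chain map. It maps the subcomplex $0\oplus CC^-$ isomorphically onto $uCC^-$. The map induced on the quotients is $\eta_t^\flat$, which is a quasi-isomorphism.
\end{proof}

\begin{remark}
For a symplectic groupoid, the map defining the cone in \cite{CMS} is a Lie derivative of the symplectic form. Cartan's formula rewrites it as a contraction followed by the de Rham differential, and the contraction is invertible. The proof above is the same computation, with $\eta^\flat$ as the contraction and $B$ as the de Rham differential.
\end{remark}

The use of the model is that its homology does not jump in families.

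\begin{proposition}\label{prop-constant}
Let $m_t$ be a deformation of $\A$ over $R_k$. The inclusion
\[
CC^-(\A)\otimes S^{k-1}\longrightarrow CC^-(m_t)
\]
is injective in homology. Consequently, for any deformation $m_t$ over $R_k$ or over $K[[t_1,\dots,t_r]]$, every cycle of $CC^-(\A)$ lifts to a cycle of $CC^-(m_t)$.
\end{proposition}

\begin{proof}
Consider the commutative square
\[
\begin{array}{ccc}
HC^-(\A)\otimes S^{k-1}&\longrightarrow&HC^-(m_t)\\
\downarrow&&\downarrow\\
HP(\A)\otimes S^{k-1}&\longrightarrow&HP(m_t).
\end{array}
\]
The left arrow is injective by Proposition \ref{prop-key}(1), and the bottom arrow is injective by Lemma \ref{lem-rigid}. So the top arrow is injective.

By the long exact sequence, reduction from $R_k$ to $R_{k-1}$ is then surjective in homology. Since boundaries lift, it is also surjective on cycles. Lifting one order at a time gives the last assertion.
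\end{proof}

In particular $\eta$ lifts. Thus every deformation of $\A$ over one of these bases underlies a deformation of the pair.

\section{Moser arguments and obstructions}

\subsection{The deformation class}

Let $(m_t,\eta_t)$ be a deformation of the pair over $K[[t]]$. Differentiating $[m_t,m_t]=0$ and $\dd_t\eta_t=0$ shows that $(\dot m_t,\dot\eta_t)$ is a cocycle in $C^2_\df(m_t,\eta_t)$. We call its class the \textbf{deformation class}. In the de Rham model it is given by
\begin{equation}\label{eq-class}
\Phi(\dot m_t,\dot\eta_t)=u\nabla\eta_t,\qquad\nabla=\frac{d}{dt}+u^{-1}I_{\dot m_t},
\end{equation}
and $\nabla$ induces Getzler's Gauss--Manin connection on $HP(m_t)$.

\begin{theorem}[Moser theorem]\label{thm-moser}
The deformation $m_t$ of $\A$ is trivial if and only if $\nabla[\eta_t]\in K[[t]]\cdot[\eta_t]$ in $HP_{2n}(m_t)$.
\end{theorem}

\begin{proof}
We first make two observations. The map $HC^-(m_t)\to HP(m_t)$ is injective. Indeed, let $z$ be a negative cyclic cycle that is exact in the periodic complex. By Proposition \ref{prop-key}(1), after subtracting a negative cyclic boundary we have $z=tz'$. By Lemma \ref{lem-rigid}, $HP(m_t)$ has no $t$-torsion, so $z'$ is again exact in the periodic complex. Iterating shows that $z$ is a boundary. A similar iteration, using Proposition \ref{prop-key}(2), shows that $[\eta_t]$ generates $HC^-_{2n}(m_t)$.

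Suppose that $\nabla[\eta_t]=\lambda[\eta_t]$. By \eqref{eq-class}, the cycle $\Phi(\dot m_t,\dot\eta_t-\lambda\eta_t)$ is exact in the periodic complex, hence in the de Rham model. By Theorem \ref{thm-model}, there is $V_t\in C^1(\A)[[t]]$ with $\dot m_t=\delta_tV_t$. Let $T_t$ be the solution of $\dot T_t=-V_tT_t$ with $T_0=\mathrm{id}$. The families $m_t$ and $T_t\cdot m$ solve the same differential equation and agree at $t=0$. So they are equal, and $m_t$ is trivial.

Conversely, if $m_t=T_t\cdot m$, then $\dot m_t=\delta_tV_t$ with $V_t=-\dot T_tT_t^{-1}$. Subtracting $\DD_t(V_t,0)$ from $(\dot m_t,\dot\eta_t)$ leaves a cocycle $(0,\zeta)$, where $\zeta$ is a cycle in $CC^-_{2n}(m_t)$. By \eqref{eq-class}, $\nabla[\eta_t]=[\zeta]$, and this is a multiple of $[\eta_t]$.
\end{proof}

Together with Theorem \ref{thm-model}, this proves Theorem \ref{intro-3}.

\subsection{Vanishing of the obstructions}

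We now make the same computation for a family that solves the equations only up to a finite order.

\begin{theorem}\label{thm-unobstructed}
Every deformation of the pair $(\A,\eta)$ over $R_k$ extends to $R_{k+1}$. The same holds for deformations of the algebra $\A$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-constant}, the second statement follows from the first.

Let $(m+D,\eta_t)$ be a deformation over $R_k$, and regard $D$ and $\eta_t$ as polynomials of degree less than $k$. Then
\begin{equation}\label{eq-obstruction}
\delta D+\tfrac12[D,D]\equiv o,\qquad(\dd+L_D)\eta_t\equiv\xi\pmod{\mm^{k+1}},
\end{equation}
for some $(o,\xi)\in C^3_\df(\A,\eta)\otimes S^k$. Adding terms $(D_k,\zeta_k)$ of degree $k$ to $(D,\eta_t)$ changes $(o,\xi)$ by $\DD(D_k,\zeta_k)$. So we must show that $(o,\xi)$ is exact.

Apply $\partial_i=\partial/\partial t_i$ to \eqref{eq-obstruction}, and reduce modulo $\mm^k$. The result is the identity
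\[
\DD_t(\partial_iD,\partial_i\eta_t)=(\partial_io,\partial_i\xi)
\]
in the complex $C^\bullet_\df(m_t,\eta_t)$ over $R_k$. The right-hand side lies in the subcomplex $C^\bullet_\df(\A,\eta)\otimes S^{k-1}$. By Theorem \ref{thm-model} and Proposition \ref{prop-constant}, the inclusion of this subcomplex is injective in cohomology. Hence $(\partial_io,\partial_i\xi)$ is exact in $C^\bullet_\df(\A,\eta)\otimes S^{k-1}$. By Euler's identity,
\[
(o,\xi)=\frac1k\sum_it_i\,(\partial_io,\partial_i\xi),
\]
and so $(o,\xi)$ is exact.
\end{proof}

\section{Moduli spaces}

\subsection{The universal deformation}

We use the following standard criterion.

\begin{lemma}\label{lem-universal}
Let $m_t=m+\sum t_iy_i+\cdots$ be a deformation over $K[[t_1,\dots,t_r]]$ of an algebra with finite dimensional Hochschild cohomology. Suppose that the classes $[y_i]$ form a basis of $HH^2$, and that every class in $HH^\bullet$ is represented by the reduction of a $\delta_t$-cocycle. Then $m_t$ is universal.
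\end{lemma}

\begin{proof}
We argue by induction on the length of the Artin base $R$. Let $J\subset R$ be a non-zero ideal with $\mm J=0$, and assume the statement for $R/J$.

Let $m'$ be a deformation over $R$. After an equivalence, we may assume that $m'\equiv f^*m_t$ modulo $J$, for some local homomorphism $f:K[[t_1,\dots,t_r]]\to R$. The difference $m'-f^*m_t$ is a cocycle with coefficients in $J$, so it equals $\sum a_iy_i+\delta w$, with $a_i\in J$ and $w\in C^1\otimes J$. Replacing $f(t_i)$ by $f(t_i)+a_i$, and $m'$ by $e^w\cdot m'$, makes the two deformations equal.

For uniqueness, suppose that $f_2^*m_t=e^V\cdot f_1^*m_t$. By induction, $a_i=f_2(t_i)-f_1(t_i)$ lies in $J$. Then \eqref{eq-gauge} gives
\[
[f_1^*m_t,V]=-\sum a_iy_i.
\]
Lift a basis of $HH^\bullet$ to $\delta_t$-cocycles. These define a chain map $HH^\bullet\otimes R\to C^\bullet(f_1^*m_t)$, which is a quasi-isomorphism because it is one modulo $\mm$. Hence $HH^2\otimes J$ injects into the cohomology of $f_1^*m_t$, and all the $a_i$ vanish.
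\end{proof}

By Proposition \ref{prop-key}(3), we can choose cocycles $x_1,\dots,x_r\in C^2(\A_+)$ whose reductions $\bar x_i$ modulo $\hbar$ represent a basis of $E^2\cong H^2_\orb$. Their classes form a basis of $HH^2(\A)$.

\begin{theorem}\label{thm-universal}
There is a series $x(t)=\sum t_ix_i+O(t^2)$ in $C^2(\A_+)[[t_1,\dots,t_r]]$ such that the product
\[
m(t)=m+\hbar\,x(t)
\]
is associative. After inverting $\hbar$ in its coefficients, $m(t)$ is a universal deformation of $\A$.
\end{theorem}

\begin{proof}
We construct the homogeneous components $x^{(k)}$ of $x(t)$ inductively, starting with $x^{(1)}=\sum t_ix_i$. Suppose that $k\geq2$ and that $m+\hbar\sum_{j<k}x^{(j)}$ is associative modulo $\mm^k$. Its associator in degree $k$ is $\hbar^2o$, where
\[
o=\tfrac12\sum_{i+j=k}[x^{(i)},x^{(j)}]\ \in\ C^3(\A_+)\otimes S^k.
\]
By Theorem \ref{thm-unobstructed}, $o$ becomes exact after inverting $\hbar$. So $o$ is a cocycle, and its class in $HH^3(\A_+)\otimes S^k$ is $\hbar$-torsion. By Proposition \ref{prop-key}(3), this class is killed by $\hbar$. Choose $x^{(k)}\in C^2(\A_+)\otimes S^k$ with $\delta x^{(k)}=-\hbar o$. Then $\delta(\hbar x^{(k)})+\hbar^2o=0$, which is associativity modulo $\mm^{k+1}$.

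We now check the hypotheses of Lemma \ref{lem-universal}. The classes $[\hbar x_i]$ form a basis of $HH^2(\A)$. By Propositions \ref{prop-key}(1) and \ref{prop-constant}, every class in $HH_\bullet(\A)$ lifts to the Hochschild homology of $m(t)$, and $\eta$ lifts to a cycle $\eta_t$. Since $\eta_t^\flat$ is a quasi-isomorphism reducing to $\eta^\flat$, every class in $HH^\bullet(\A)$ lifts as well.
\end{proof}

\subsection{The algebra of invariants}

Now let $\A=W\rtimes G$, and let $e=|G|^{-1}\sum_gg$. Then $e$ is an idempotent and $e\A e\cong W^G$. The Morita equivalence used in the next proof is the one of \cite{DE}; we recall the argument.

\begin{theorem}\label{thm-invariants}
In setting \textup{(A)}, the algebra $W^G$ has a universal deformation over $K[[t_1,\dots,t_r]]$.
\end{theorem}

\begin{proof}
If $I$ is a non-zero ideal of $W$, then the reduction of $I\cap\Oo[[\hbar]]$ modulo $\hbar$ is a non-zero Poisson ideal of $\Oo$. Since $X$ is symplectic and connected, this ideal is $\Oo$, and so $I$ contains a unit. Thus $W$ is simple.

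Suppose that $a\star f=g(f)\star a$ for some $a\neq0$ and all $f$. The leading coefficient $a_0$ of $a$ satisfies $a_0(f-g(f))=0$ for all $f\in\Oo$, which forces $g=1$. So $G$ acts by outer automorphisms, and $\A$ is simple \cite{Montgomery}. In particular $\A e\A=\A$.

It follows that the restriction map $F\mapsto eFe$, from $C^\bullet(\A)$ to $C^\bullet(e\A e)$, is a homotopy equivalence; here we use unnormalized cochains. The usual homotopies \cite{Loday} involve, in each degree, multiplication by finitely many fixed elements of $\A$. They therefore preserve $\hbar$-adic continuity.

Let $*$ denote the product $m(t)$ of Theorem \ref{thm-universal}, and lift $e$ to an idempotent $e_t$ for $*$. The map $j(a)=e_t*a*e_t$ identifies $e\A e[[t]]$ with the corner algebra of $e_t$. It thus defines a deformation $\mu_t$ of $e\A e$. Expanding $j(\mu_t(a,a'))=j(a)*j(a')$ to first order, and multiplying by $e$ on both sides, shows that the linear coefficients of $\mu_t$ are cohomologous to the cocycles $\hbar\,ex_ie$. These form a basis of $HH^2(e\A e)$.

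Restriction to the corner of $e_t$ is a chain map $C^\bullet(m(t))\to C^\bullet(\mu_t)$ that reduces to $F\mapsto eFe$. Hence every class in $HH^\bullet(e\A e)$ lifts to $\mu_t$, and Lemma \ref{lem-universal} applies.
\end{proof}

This completes the proof of Theorem \ref{intro-1}.

\subsection{Classification of quantizations}

Since $m(t)$ has no poles in $\hbar$, we can substitute for $t$ any $\tau\in(\hbar\C[[\hbar]])^r$. The resulting product $m(\tau)$ agrees with $m$ modulo $\hbar^2$, so it is a quantization of $\A_0$. For $a\in\C^r$ and $j\geq1$ we have
\begin{equation}\label{eq-shift}
m\big(\tau+\hbar^ja+O(\hbar^{j+1})\big)\equiv m(\tau)+\hbar^{j+1}\sum a_i\bar x_i\pmod{\hbar^{j+2}}.
\end{equation}

\begin{theorem}\label{thm-classification}
Every quantization of $\A_0$ is equivalent to $m(\tau)$ for exactly one $\tau\in(\hbar\C[[\hbar]])^r$.
\end{theorem}

\begin{proof}
Write $\delta_0=[m_0,\cdot]$, and let $m'$ be a quantization. After an equivalence we have $m'\equiv m\pmod{\hbar^2}$.

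Suppose inductively that $m'=m(\tau)+\hbar^k(z_0+\hbar z_1+\cdots)$, with $k\geq2$. The associativity of $m'$ and of $m(\tau)$, in orders $\hbar^k$ and $\hbar^{k+1}$, gives
\[
\delta_0z_0=0,\qquad\delta_0z_1+[m_1,z_0]=0.
\]
So $z_0$ defines a class in $E^2$, and we can write
\[
z_0=\sum a_i\bar x_i+[m_1,v]+\delta_0w,\qquad\text{with }\ \delta_0v=0.
\]
Put $V=\hbar^{k-1}v+\hbar^kw$. By \eqref{eq-gauge} and \eqref{eq-shift},
\[
e^V\cdot m'\equiv m(\tau+\hbar^{k-1}a)\pmod{\hbar^{k+1}}.
\]
The successive corrections converge $\hbar$-adically, which proves existence.

For uniqueness, suppose that $m(\tau')=e^V\cdot m(\tau)$, where $\tau'-\tau=\hbar^ja+O(\hbar^{j+1})$ and $a\neq0$. The operator $\Theta_V$ is the identity modulo $\hbar$. So \eqref{eq-gauge} and \eqref{eq-shift} give
\[
[m(\tau),V]=-\hbar^{j+1}y,\qquad y\equiv\sum a_i\bar x_i\pmod\hbar.
\]
Thus $y$ is a Hochschild cocycle of $m(\tau)$ whose class is $\hbar$-torsion. By Proposition \ref{prop-key}(3), applied to the quantization $m(\tau)$, the class of $\sum a_i\bar x_i$ lies in $\im\beta$. This contradicts the choice of the $x_i$.
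\end{proof}

Together with Theorem \ref{thm-universal}, this proves Theorem \ref{intro-2}. The bijection depends on the choice of $m$ and of $x(t)$.

\section{Examples}

We describe a family of examples in which the obstruction space does not vanish. Let $\Sigma$ be either a connected smooth affine symplectic surface, or a closed connected surface with an area form. Denote its Betti numbers by $b_i$. Let $G=S_n$ act on $X=\Sigma^n$, with $n\geq2$.

The components of $IX$ of codimension two are the fixed loci of the transpositions, and they form a single orbit. By \eqref{eq-orb} and the K\"unneth formula,
\[
H^2_\orb\cong H^2(\Sigma)\oplus\Lambda^2H^1(\Sigma)\oplus\C.
\]
The same components contribute a copy of $H^1(\Sigma)$ to $H^3_\orb$.

\begin{corollary}
For any $S_n$-invariant star product on $\Sigma^n$, the algebra $W\rtimes S_n$ has a universal deformation with $b_2+\binom{b_1}{2}+1$ parameters. If $\Sigma$ is affine, so does $W^{S_n}$.
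\end{corollary}

\begin{example}
If $\Sigma$ is affine and $b_1=0$, then $H^3_\orb=0$, which is the situation of \cite{EO}. Take instead for $\Sigma$ the complement in $\mathbb{P}^2$ of a smooth conic and a transverse line, with its logarithmic symplectic form. Then $b_1=b_2=1$, so $H^3_\orb\neq0$, and $\Sigma$ is not the cotangent bundle of a curve. The quantized symmetric powers of $\Sigma$ have a universal deformation with two parameters.
\end{example}

\begin{example}
If $\Sigma$ is closed of genus $g$, the universal deformation has $g(2g-1)+2$ parameters. For $g\geq1$ and $n\geq3$, the obstruction space is non-zero and there are non-abelian isotropy groups, so this case is not covered by \cite{HT}.
\end{example}

\end{document}
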